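\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\UN}{\mathrm U(N)}
\newcommand{\uN}{\mathfrak u(N)}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\sk}{\operatorname{skew}}
\newcommand{\exc}{\operatorname{exc}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pl}{\mathsf p}
\newcommand{\bF}{\mathbf F}
\newcommand{\cL}{\mathcal L}
\newcommand{\nn}[1]{[\![#1]\!]}
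\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1. }}

\title{The master field of the lattice principal chiral model at weak coupling in dimension three and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the large $N$ limit of the $\UN$ principal chiral model on $\Z^d$, $d\geq3$. We prove that all invariant single-trace observables converge to deterministic limits as soon as the inverse 't~Hooft coupling $\beta$ exceeds a constant that depends only on $d$. The large $N$ limit commutes with the infinite volume limit and is the same for all translation invariant Gibbs measures. We also show that it equals the sum of the planar diagrams of the spin-wave expansion, and that this massless expansion has a positive radius of convergence, uniformly in the volume. In particular, the free energy converges, and its limit is analytic at weak coupling.
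\end{abstract}

\tableofcontents

\section{Introduction}

The principal chiral model assigns a unitary matrix $U_x\in\UN$ to each site of the torus $\Lambda_L=(\Z/L\Z)^d$, according to the probability measure
\begin{equation}\label{eq:model}
\mu_{N,L}(dU)=\frac{1}{Z_{N,L}(\beta)}e^{-\beta N^2H(U)}\prod_x dU_x,\qquad
H(U)=\sum_{\{x,y\}\text{ edge}}\big(1-\re\tr U_x^*U_y\big).
\end{equation}
Here $dU_x$ is the Haar probability measure and $\tr=\frac1N\Tr$. It is the standard spin analogue of lattice gauge theory, see \cite{GS81,RCV98}. Since the work of 't~Hooft \cite{tH74}, one expects that for $N\to\infty$ at fixed $\beta$ the observables
\begin{equation}\label{eq:obs}
\tr\big(U_{x_1}U_{y_1}^*\cdots U_{x_n}U_{y_n}^*\big)
\end{equation}
become deterministic. The collection of their limits is called the \emph{master field}. For large $\beta$, that is, at weak coupling, it should be given by planar Feynman diagrams. This leads to two questions.
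\begin{itemize}
\item[(Q1)] Does the master field exist at weak coupling, in a range of $\beta$ that does not shrink as the volume grows?
\item[(Q2)] Does the planar expansion converge in infinite volume, and is its sum the actual large $N$ limit?
\end{itemize}
To our knowledge both questions were open in every dimension $d\geq2$. We answer them for $d\geq3$.
\begin{itemize}
\item (Qualitative result, answering (Q1)). For $\beta\geq\beta_0(d)$ the master field exists on every even torus and on $\Z^d$. The limits $N\to\infty$ and $L\to\infty$ may be taken in any order, see Theorem~\ref{T:1}.
\item (Quantitative result, answering (Q2)). The planar coefficients grow at most geometrically, uniformly in $L$ and in the sites in \eqref{eq:obs}, and the planar series sums to the master field, see Theorem~\ref{T:2}. Corollary~\ref{C:free} gives the free energy.
\end{itemize}
We first place these results in the literature and then describe the method.

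\smallskip
\emph{Strong coupling.} For a fixed number of unitary matrices and a small interaction, the large $N$ limit was constructed by Collins, Guionnet and Maurel-Segala \cite{CGM09}; see \cite{GN15} for higher orders. For lattice gauge theories, results that are uniform in the volume are due to Chatterjee \cite{Cha19}, Shen, Zhu and Zhu \cite{SZZ23}, and recently Lemoine \cite{Lem26}. All of them concern strong coupling, where the measure is a perturbation of Haar measure. Already in the solvable one-dimensional model, a phase transition separates this regime from weak coupling \cite{GW80}.

\smallskip
\emph{Convex and low temperature matrix models.} Guionnet and Shlyakhtenko \cite{GS09} proved uniqueness and analyticity for locally strictly convex potentials by means of free Langevin dynamics. Guionnet and Maurel-Segala \cite{GM22} treated several non-convex models at low temperature, and they point out that convergence is open for most multi-matrix models. In these works the number of matrices is fixed. In \eqref{eq:model}, even after removing the global symmetry, the smallest eigenvalue of the Hessian of $H$ at its minimum is of order $L^{-2}$. A direct use of local convexity therefore requires $\beta\to\infty$ as $L\to\infty$.

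\smallskip
\emph{Planar and spin-wave expansions.} The number of planar diagrams grows only exponentially with their order, which underlies the convergence theorems of 't~Hooft \cite{tH82,tH83}. In our setting the propagator is not summable, and individual diagrams contain mass terms that cancel only by symmetry. Moreover, convergence of the series would not by itself identify its sum with the limit of the matrix integral. For fixed $N$ and $d\geq3$, long-range order follows from the infrared bound of Fr\"ohlich, Simon and Spencer \cite{FSS76}. For vector models the spin-wave expansion is known to be asymptotic; see Giuliani and Ott \cite{GO23} and the references there, in particular to the work of Balaban.

\smallskip
\emph{Convexity up to a null Lagrangian.} The edge variables $U_yU_x^*$ form a flat connection. The linear part of the flatness condition can thus be exchanged for its quadratic part. This shows that $H$ has a uniformly convex quadratic lower bound that touches it at $U$, provided the current of $U$ and its stream function are small in operator norm, see Remark~\ref{R:convex}. Restoring convexity by a null Lagrangian is a technique from nonlinear elasticity \cite{FT02,CDKM06}. It is combined with $L^\infty$ bounds on correctors in \cite{NS18,NSV21}. Here the required bound comes from the diamagnetic inequality \cite{BFS79}. It holds with probability $1-O(e^{-2N})$ at each site, because the gradient of the Green function is square summable for $d\geq3$.

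\smallskip
\emph{Dynamics.} As in \cite{GS09}, we deduce uniqueness from the contraction of a Langevin dynamics. We use the dynamics of the left-invariant $H^1$ metric. This metric is familiar from loop groups \cite{Fre88,DL96}, and the dynamics is known in numerical work as Fourier acceleration \cite{BKK85}. We construct a coupling that contracts at a rate independent of $N$ and $L$. For (Q2) we expand the dynamics in the noise strength, as in stochastic perturbation theory \cite{PW81}. Operator norm bounds up to order $n$ control the linearized dynamics up to order $n$. A martingale inequality then gives operator norm bounds at order $n+1$. No individual diagram has to be estimated.

\bigskip
\noindent\textbf{Structure of the paper.} Section~\ref{S:main} contains the main results. Sections~\ref{S:det} and \ref{S:stoch} contain the deterministic and the stochastic auxiliary results; in each, the statements precede the proofs. Theorem~\ref{T:1} is proved in Section~\ref{S:qual}, and Theorem~\ref{T:2} and Corollary~\ref{C:free} in Section~\ref{S:quant}. Two standard estimates are proved in the appendices.

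\medskip
\noindent\textbf{Notation.}
\begin{itemize}
\item $C$ denotes constants that depend only on $d$. Further dependences are shown as subscripts.
\item $\Lambda$ is $\Z^d$ or $\Lambda_L$, where $L\geq4$ is always even. The edge $e=(x,i)$ runs from $e^-=x$ to $e^+=x+\mathbf e_i$. For a field $z$ on sites, $z_\pm$ is the edge field $e\mapsto z_{e^\pm}$, and $\nabla z=z_+-z_-$.
\item For a plaquette $\pl=(x,i,j)$ with $i<j$ and an edge field $\eta$,
\[
(\curl\eta)_\pl=\eta_{(x,i)}+\eta_{(x+\mathbf e_i,j)}-\eta_{(x+\mathbf e_j,i)}-\eta_{(x,j)}=:\sum_{e\in\pl}s(\pl,e)\eta_e.
\]
The Laplacian $\Delta=\nabla^*\nabla\geq0$ and other convolutions act componentwise. We have $\curl\nabla=0$ and $\nabla\nabla^*+\curl^*\curl=\Delta$.
\item For matrices, $\langle A,B\rangle=\re\tr A^*B$, $|A|^2=\langle A,A\rangle$ and $\sk A=\frac12(A-A^*)$. The operator norm is $\|A\|$, so that $|AB|,|BA|\leq\|A\||B|$. For a field $\zeta$, $\|\zeta\|_q$ is the $\ell^q$ norm of $|\zeta|$.
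\item $(T_\nu)$ is an orthonormal basis of $\uN$ for $N^2\langle\cdot,\cdot\rangle$. It satisfies
\begin{equation}\label{eq:magic}
\sum_\nu T_\nu AT_\nu=-\tr A,\qquad\sum_\nu\tr(AT_\nu)\tr(BT_\nu)=-N^{-2}\tr(AB).
\end{equation}
\item For $z:\Lambda\to\uN$ we set $X_zf(U)=\frac d{ds}\big|_{s=0}f\big((U_xe^{sz_x})_x\big)$. Then $[X_z,X_k]=X_{[z,k]}$. We write $X_x^\nu$ if $z=\delta_xT_\nu$.
\end{itemize}

\section{Setting and main results}\label{S:main}

Throughout, $d\geq3$. We denote by $\mathcal G_N(\beta)$ the set of translation invariant Gibbs (DLR) measures on $\UN^{\Z^d}$ for the Hamiltonian $\beta N^2H$.

\begin{definition}
A \emph{word} $w$ is a finite product of letters $u_x^{\pm1}$, $x\in\Z^d$. Its length is $|w|$, and $w(U)$ is obtained by substituting $U_x$ for $u_x$; on $\Lambda_L$, sites are read modulo $L$. We abbreviate $\tr w(U)$ by $\tr w$. A \emph{loop} is a word of the form $u_{x_1}u_{y_1}^{-1}\cdots u_{x_n}u_{y_n}^{-1}$.
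\end{definition}

\begin{theorem}[Existence and uniqueness of the master field]\label{T:1}
There is $\beta_0=\beta_0(d)<\infty$ such that the following holds for all $\beta\geq\beta_0$ and all loops $w$.
\begin{enumerate}[label=(\roman*)]
\item (Finite volume). For every $L$ there is a number $\tau_{\beta,L}(w)$ with
\[
\lim_{N\to\infty}\mu_{N,L}\big[|\tr w-\tau_{\beta,L}(w)|^2\big]=0.
\]
\item (Infinite volume). There is a number $\tau_\beta(w)$ with
\[
\lim_{N,L\to\infty}\mu_{N,L}\big[|\tr w-\tau_\beta(w)|^2\big]=0,\qquad
\lim_{N\to\infty}\ \sup_{\mu\in\mathcal G_N(\beta)}\mu\big[|\tr w-\tau_\beta(w)|^2\big]=0.
\]
No relation between $N$ and $L$ is required. In particular, $\tau_{\beta,L}(w)\to\tau_\beta(w)$ as $L\to\infty$.
\end{enumerate}
\end{theorem}

Since $|\tr w|\leq1$, expectations of products of loop observables factorize in the limit.

\begin{theorem}[Convergence of the planar expansion]\label{T:2}
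The constant $\beta_0(d)$ can be chosen such that the following holds for all $\beta\geq\beta_0$ and all loops $w$.
\begin{enumerate}[label=(\roman*)]
\item (Spin-wave coefficients). There are polynomials $Q_{k,L,w}$, independent of $N$ and $\beta$, such that for all $m,N\geq1$,
\[
\Big|\mu_{N,L}[\tr w]-\sum_{k<m}Q_{k,L,w}(N^{-2})\beta^{-k}\Big|\leq C_{m,L,w}\,\beta^{-m}.
\]
\item (Planar series). The planar coefficients $\pi_{k,L}(w):=Q_{k,L,w}(0)$ satisfy
\begin{equation}\label{eq:planar}
|\pi_{k,L}(w)|\leq2^{|w|}(\beta_0/4)^k,\qquad\tau_{\beta,L}(w)=\sum_{k\geq0}\pi_{k,L}(w)\beta^{-k}.
\end{equation}
\item (Infinite volume). The limits $\pi_k(w)=\lim_{L\to\infty}\pi_{k,L}(w)$ exist, and $\tau_\beta(w)=\sum_{k\geq0}\pi_k(w)\beta^{-k}$.
\end{enumerate}
\end{theorem}

For fixed $N$ and $L$, the expansion in (i) is the Laplace expansion around constant configurations. Its Feynman diagrams of genus $j$ carry the factor $N^{-2j}$ \cite{tH74}. Thus $\pi_{k,L}(w)$ is the sum of the planar diagrams of order $k$.

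\begin{corollary}[Free energy]\label{C:free}
Let $\beta\geq\beta_0$, $w_0=u_{\mathbf e_1}u_0^{-1}$ and $\lambda(\xi)=\sum_{i=1}^d(2-2\cos\xi_i)$. Then
\[
\lim_{N,L\to\infty}-\frac{\log Z_{N,L}(\beta)}{N^2L^d}
=\frac12\log\beta+\frac34+\frac12\int_{[-\pi,\pi]^d}\log\lambda(\xi)\frac{d\xi}{(2\pi)^d}
+d\sum_{k\geq2}\frac{\pi_k(w_0)}{k-1}\beta^{1-k}.
\]
\end{corollary}

\begin{remark}
We do not optimize $\beta_0$. The assumption $d\geq3$ is essential for our estimates, and we make no claim about $d=2$ or about lattice gauge theory.
\end{remark}

\section{Deterministic intermediate results}\label{S:det}

\subsection{Decomposition of the current}

To a configuration $U$ we associate the edge fields
\[
g=U_+U_-^*,\qquad a=U_-^*U_+,\qquad J=\sk a.
\]
The matrices $g_e$ and $a_e$ are unitarily conjugate. The current $J$ satisfies $X_zH=\sum_e\langle J_e,\nabla z_e\rangle$. For a finitely supported real edge field $c$ we write $J(c)=\sum_ec_eJ_e$.

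Let $\Pi=1-\frac1{4d}\Delta$. On $\Lambda_L$, let $G$ be the inverse of $\Delta$ on functions of mean zero, extended by zero on constants. On $\Z^d$ we fix $n\geq1$ and use the finite range approximation $G=\frac1{4d}\sum_{k<n}\Pi^k$, so that $G\Delta=1-\Pi^n$. In both cases $0\leq G\Delta\leq1$, and we set
\[
K=G\nabla^*,\qquad P=\nabla K,\qquad\Gamma=KK^*=G^2\Delta.
\]
On the torus, $P$ is the orthogonal projection onto gradients. The following standard bound is proved in Appendix~\ref{A:green}.

\begin{lemma}\label{L:green}
Uniformly in $L$ and $n$, the differences of order $j\in\{1,2\}$ of the kernel of $G$ satisfy $|\nabla^jG(x)|\leq C(1+|x|)^{2-d-j}$.
\end{lemma}

Since $d\geq3$, it follows that
\begin{equation}\label{eq:kernels}
\|\nabla G\|_2+\|\nabla G\|_{5/3}+\|\nabla^2G\|_{10/9}+\sum_fP(e,f)^2(1+|e^--f^-|)^2\leq C.
\end{equation}
The Hodge decomposition of the current reads
\begin{equation}\label{eq:hodge}
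J=\nabla\varphi+\curl^*b+L^{-1}h+r,\qquad\varphi=\Gamma\nabla^*J,\quad b=\Gamma\curl J.
\end{equation}
On the torus, $r=0$ and $h$ is the constant edge field with components $h_i=L^{1-d}\sum_xJ_{(x,i)}$. On $\Z^d$ all terms containing $h$ are omitted, and $r=(1-\Gamma\Delta)J=\Pi^n(2-\Pi^n)J$. By \eqref{eq:kernels},
\begin{equation}\label{eq:l2}
b_\pl\text{ and }h_i\text{ are of the form }J(c)\text{ with }\|c\|_2\leq C,\qquad r_e=J(c)\text{ with }\|c\|_2\leq2\|\Pi^n\delta_0\|_2.
\end{equation}

\subsection{Null Lagrangians}

We fix $\theta=\frac1{10d}$. The \emph{excess} of a matrix $A$ is
\begin{equation}\label{eq:exc}
\exc(A)=\min_{\|A'\|\leq\theta}|A-A'|=\Big(\tr\big(\sqrt{A^*A}-\theta\big)_+^2\Big)^{1/2}.
\end{equation}

\begin{lemma}\label{L:null}
Let $Z\in\UN^\Lambda$ and $\eta=Z_+Z_-^*-1$. For every matrix $A$, every plaquette $\pl$, and every closed coordinate line $\ell$ of the torus,
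\[
|\langle(\curl\eta)_\pl,A\rangle|\leq\frac\theta2\sum_{e\in\pl}|\eta_e|^2+8\exc(A),\qquad
\Big|\Big\langle\sum_{e\in\ell}\eta_e,A\Big\rangle\Big|\leq\theta L\sum_{e\in\ell}|\eta_e|^2+2L\exc(A).
\]
\end{lemma}

\begin{remark}\label{R:convex}
On the torus, suppose that $a_e-1$, $b_\pl$ and $h_i$, computed for $U$, all have operator norm at most $\theta$. Let $V$ be arbitrary and $Z=U^*V$. Then $\eta=U_+^*(g(V)-g(U))U_-$ and $\eta+\eta^*=-\eta^*\eta$. Expanding $H=\frac12\|g-1\|_2^2$ and using \eqref{eq:hodge} and Lemma~\ref{L:null}, we get
\[
H(V)\geq H(U)+\sum_e\langle\nabla\varphi_e,\eta_e\rangle+\tfrac14\|\eta\|_2^2.
\]
We will use this convexity only in the dynamical form of Lemma~\ref{L:contract}.
\end{remark}

\subsection{Linearization on the torus}\label{S:lin}

Here $\Lambda=\Lambda_L$, and configurations are pinned by $U_0=1$. Set $K^\circ(x,e)=K(x,e)-K(0,e)$, $\Gamma^\circ=K^\circ K^{\circ*}$ and $\varphi^\circ=K^\circ J=\varphi-\varphi_0$. Then
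\begin{equation}\label{eq:pinned}
\nabla K^\circ=P,\qquad K^\circ P=K^\circ=\Gamma^\circ\nabla^*,\qquad\Gamma^\circ(x,x)=\sum_eK^\circ(x,e)^2\leq C.
\end{equation}
For $\alpha=(e,\nu)$ let $k_\alpha=K^\circ(\cdot,e)T_\nu$. For real $\eps$ consider the operator
\[
\cL^\circ=\frac{\eps^2}2\sum_\alpha X_{k_\alpha}^2-X_{\varphi^\circ(U)}.
\]
Let $\mathcal O$ be the set of the matrix valued functions $U_x-1$, $a_e-1$, $\varphi^\circ_x$, $b_\pl$ and $h_i$, for all indices. We write $\bF(U)=(F(U))_{F\in\mathcal O}$. For any such family of matrices, $\|\bF\|$ denotes the maximum of their operator norms.

\begin{lemma}\label{L:lin}
There are real linear maps $S_\alpha,R,\mathcal D_F$ and real bilinear maps $\mathcal M,\mathcal D'_F$, independent of $U$ and $\eps$, with the following properties. Let $z:\Lambda\to\uN$ with $z_0=0$, and let $\zeta=\nabla z$.
\begin{enumerate}[label=(\roman*)]
\item For smooth $f$,
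\[
X_z\cL^\circ f=\cL^\circ X_zf+\eps^2\sum_\alpha X_{k_\alpha}X_{K^\circ S_\alpha\zeta}f+X_{K^\circ\mathcal B\zeta}f,\qquad
\mathcal B\zeta:=-\zeta+\eps^2R\zeta-\mathcal M(\bF(U),\zeta).
\]
The fields $S_\alpha\zeta$ and $\mathcal B\zeta$ are $\uN$-valued gradients.
\item For $F\in\mathcal O$ we have $X_zF=\mathcal D_F\zeta+\mathcal D_F'(\bF(U),\zeta)$.
\item For every family of matrices $\bF$,
\[
\sum_\alpha\|S_\alpha\zeta\|_2^2+\|R\zeta\|_2^2+|\mathcal D_F\zeta|^2\leq C\|\zeta\|_2^2,\qquad
\|\mathcal M(\bF,\zeta)\|_2+|\mathcal D'_F(\bF,\zeta)|\leq C\|\bF\|\|\zeta\|_2.
\]
\end{enumerate}
\end{lemma}

\subsection{Proofs of deterministic intermediate results}

\begin{proof}[Proof of Lemma~\ref{L:null}]
Since $|\eta_e|\leq2$, we may assume $\|A\|\leq\theta$. The ordered products of $1+\eta$ along the two paths from $x$ to $x+\mathbf e_i+\mathbf e_j$ agree. Hence
\[
(\curl\eta)_\pl=\eta_{(x+\mathbf e_j,i)}\eta_{(x,j)}-\eta_{(x+\mathbf e_i,j)}\eta_{(x,i)}.
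\]
The first bound follows from $|\langle BB',A\rangle|\leq\|A\||B||B'|$.

Let $\eta_1,\dots,\eta_L$ be the successive values along $\ell$, and put $Y_j=(1+\eta_j)\cdots(1+\eta_1)$. Since $Y_0=Y_L=1$, telescoping gives $\sum_j\eta_j=-\sum_j\eta_j(Y_{j-1}-1)$. Moreover $|Y_j-1|\leq\sum_k|\eta_k|$. Thus $|\langle\sum_j\eta_j,A\rangle|\leq\theta(\sum_j|\eta_j|)^2\leq\theta L\sum_j|\eta_j|^2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:lin}]
Write $z=K^\circ\zeta=\bar z+\tilde z$, where $\bar z$ is constant and $\tilde z=K\zeta$ has mean zero. By \eqref{eq:kernels} and the inequalities of Young and Poincar\'e,
\begin{equation}\label{eq:sobolev}
\|z\|_\infty+|\bar z|+\|\tilde z\|_{10}+L^{-1}\|\tilde z\|_2\leq C\|\zeta\|_2.
\end{equation}
We will use the identities
\begin{equation}\label{eq:leibniz}
\nabla[z,k]=[\zeta,k_+]+[z_-,\nabla k],\qquad X_za=az_+-z_-a,\qquad X_zJ=\sk(a\zeta)+[J,z_-].
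\end{equation}

\step1 The second order part.

Set $S_\alpha\zeta=P[\zeta,(k_\alpha)_+]$ and $\mathcal Ak=K^\circ[z_-,\nabla k]$. Then $[z,k_\alpha]=K^\circ S_\alpha\zeta+\mathcal Ak_\alpha$. On $\uN$-valued fields vanishing at $0$, consider the scalar product $N^2\sum_e\langle\nabla k_e,\nabla k'_e\rangle$. For it, $\mathcal A$ is antisymmetric and $(k_\alpha)$ is a Parseval frame. So the tensor $\sum_\alpha k_\alpha\otimes\mathcal Ak_\alpha$ is antisymmetric, and
\[
2\sum_\alpha X_{k_\alpha}X_{\mathcal Ak_\alpha}=\sum_\alpha X_{[k_\alpha,\mathcal Ak_\alpha]}.
\]
Now sum $[X_z,X_k^2]=2X_kX_{[z,k]}+X_{[[z,k],k]}$ over $k=k_\alpha$. The terms containing $\mathcal A$ cancel, and we obtain
\[
\Big[X_z,\frac12\sum_\alpha X_{k_\alpha}^2\Big]=\sum_\alpha X_{k_\alpha}X_{K^\circ S_\alpha\zeta}+X_{K^\circ R\zeta},\qquad
R\zeta:=\frac12\nabla\sum_\alpha[K^\circ S_\alpha\zeta,k_\alpha].
\]
By \eqref{eq:magic}, $\sum_\nu|[A,T_\nu]|^2\leq2|A|^2$ and $\sum_\nu[[A,T_\nu],T_\nu]=-2(A-\tr A)$. The first relation and \eqref{eq:pinned} give the bound on $S_\alpha$. The second gives
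\[
(R\zeta)_e=-\sum_f\Big(P(e,f)\Gamma^\circ(e^+,f^+)+K^\circ(e^-,f)K^\circ(f^+,e)\Big)(\zeta_f-\tr\zeta_f).
\]
Both scalar kernels define bounded operators on $\ell^2$. Indeed, for real edge fields $\xi,\xi'$, the bound $\|P\|\leq1$ yields
\[
\Big|\sum_{e,f}\xi_eP(e,f)\Gamma^\circ(e^+,f^+)\xi'_f\Big|
\leq\sum_{f'}\|\xi K^\circ(\cdot,f')_+\|_2\,\|\xi'K^\circ(\cdot,f')_+\|_2,
\]
and Cauchy--Schwarz yields
\[
\Big|\sum_{e,f}\xi_eK^\circ(e^-,f)K^\circ(f^+,e)\xi'_f\Big|
\leq\Big(\sum_{e,f}\xi_e^2K^\circ(e^-,f)^2\Big)^{\frac12}\Big(\sum_{e,f}\xi_f'^2K^\circ(f^+,e)^2\Big)^{\frac12}.
\]
By \eqref{eq:pinned}, both right-hand sides are at most $C\|\xi\|_2\|\xi'\|_2$. These bounds extend to fields with values in a Hilbert space, which gives the bound on $R$.

\step2 The first order part.

We have $[X_z,X_{\varphi^\circ(U)}]=X_v$ with $v=[z,\varphi^\circ]+K^\circ X_zJ$. Since $\nabla v=P\nabla v$, \eqref{eq:leibniz} gives
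\[
\nabla v=\zeta+P\Big(\sk((a-1)\zeta)+[\zeta,\varphi^\circ_+]+[J-\nabla\varphi,z_-]\Big).
\]
Insert $J-\nabla\varphi=\curl^*b+L^{-1}h$, and let $z_\pl$ be the value of $z$ at the base point of $\pl$. The projection $P$ annihilates $\curl^*([b_\pl,z_\pl])_\pl$ and the constant field $[h,\bar z]$. Therefore $\nabla v=\zeta+\mathcal M(\bF,\zeta)$, where $\mathcal M(\bF,\zeta)$ is the image under $P$ of the field
\[
e\mapsto\sk((a_e-1)\zeta_e)+[\zeta_e,\varphi^\circ_{e^+}]+\sum_{\pl\ni e}s(\pl,e)[b_\pl,z_{e^-}-z_\pl]+L^{-1}[h_e,\tilde z_{e^-}].
\]
Each $z_{e^-}-z_\pl$ is either zero or the value of $\zeta$ on an edge of $\pl$. Together with \eqref{eq:sobolev} this gives the bound on $\mathcal M$. Steps 1 and 2 prove (i).

\step3 Derivatives of the observables.

For $U_x-1$ and $a_e-1$, the claims follow from $X_zU_x=U_xz_x$, \eqref{eq:leibniz} and \eqref{eq:sobolev}. Every other $F\in\mathcal O$ equals $J(c)$ with $\|c\|_2+\|\nabla c\|_{10/9}\leq C$, by \eqref{eq:kernels}. Here $\nabla c$ collects all first differences of the components of $c$. Put $\psi=c\tilde z_-$. By \eqref{eq:leibniz}, \eqref{eq:hodge} and summation by parts,
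\[
X_zF=\sum_ec_e\sk(a_e\zeta_e)+[F,\bar z]+\sum_x[\varphi^\circ_x,(\nabla^*\psi)_x]+\sum_\pl[b_\pl,(\curl\psi)_\pl]+L^{-1}\sum_e[h_e,\psi_e].
\]
This has the form stated in (ii). The bounds follow from $\|c\zeta\|_1\leq C\|\zeta\|_2$, from \eqref{eq:sobolev}, and from
\[
\|\nabla\psi\|_1+L^{-1}\|\psi\|_1\leq C\big(\|c\|_2\|\zeta\|_2+\|\nabla c\|_{10/9}\|\tilde z\|_{10}+L^{-1}\|c\|_2\|\tilde z\|_2\big)\leq C\|\zeta\|_2.\qedhere
\]
\end{proof}

\section{Stochastic intermediate results}\label{S:stoch}

\subsection{Operator norm bounds and loop equations}

In this subsection $\mu$ is either $\mu_{N,L}$ or an element of $\mathcal G_N(\beta)$.

\begin{lemma}\label{L:apriori}
Let $\beta\geq24$. For all finitely supported real $c$, all $t\geq1$ and all edges $e$,
\[
\mu\big(\|J(c)\|>6t\beta^{-1/2}\|c\|_2\big)\leq4e^{-2Nt^2},\qquad
\mu\big(\|a_e-1\|>2\|J_e\|\big)\leq2e^{-\beta N/4}.
\]
\end{lemma}

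For a word $w$ and a site $x$, define
\begin{equation}\label{eq:SD}
\mathcal S_x(w)=\beta\tr\big((\nabla^*J)_xw\big)+\sum_{w=w_1u_xw_2}\tr(w_1u_x)\tr w_2-\sum_{w=w_1u_x^{-1}w_2}\tr w_1\tr(u_x^{-1}w_2).
\end{equation}
This is a polynomial in traces of words, with coefficients independent of $N$. The usual loop (Schwinger--Dyson) equations take the following form.

\begin{lemma}\label{L:SD}
We have $\mu[|\mathcal S_x(w)|^2]\leq C_{\beta,|w|}N^{-2}$.
\end{lemma}

\subsection{Langevin dynamics in the $H^1$ metric}

Let $\eps^2=2/\beta$. Let $(B_e)$ be independent standard Brownian motions in the real Euclidean space $(\C^{N\times N},N^2\langle\cdot,\cdot\rangle)$, independent of the initial data. We consider the It\^o equation
\begin{equation}\label{eq:SDE}
dU_x=U_x\Big(\eps(K\,dW)_x-\varphi_x(U)\,dt-\tfrac{\eps^2}2\Gamma(0)\,dt\Big),\qquad dW=\sk(U_+^*\,dB\,U_-).
\end{equation}
By L\'evy's theorem, the $W_e$ are independent standard Brownian motions in $\uN$. The generator is therefore
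\begin{equation}\label{eq:gen}
\cL=\frac1\beta\sum_{x,y,\nu}\Gamma(x-y)\big(X_x^\nu-\beta N^2(X_x^\nu H)\big)X_y^\nu.
\end{equation}
The coefficients are smooth and of finite range. The usual Picard iteration thus gives a unique strong solution in $\UN^\Lambda$, which is covariant under translations (on $\Z^d$ one uses a weighted $\ell^2$ norm, as in \cite{SZZ23}). On the torus, $\mu_{N,L}$ is reversible. The dependence of $W$ on $U$ does not affect the law of a solution, but it determines the coupling below.

For a random configuration with translation invariant law, we set
\[
\mathcal E(U)=\E\Big[\sum_i\Big(\exc(a_{(0,i)}-1)+\exc(h_i)+|r_{(0,i)}|\Big)+\sum_{i<j}\exc(b_{(0,i,j)})\Big].
\]

\begin{lemma}[Contraction]\label{L:contract}
Let $\beta\geq\beta_1(d)$. Let $U,V$ solve \eqref{eq:SDE} with the same $B$, and suppose that the law of $(U(0),V(0))$ is translation invariant. Then for every loop $w$,
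\[
\E|\tr w(U(t))-\tr w(V(t))|^2\leq C_w\Big(e^{-t}+\int_0^te^{-(t-s)}\big(\mathcal E(U(s))+\mathcal E(V(s))\big)ds\Big).
\]
The constants $\beta_1$ and $C_w$ do not depend on $N$, $L$ or $n$.
\end{lemma}

\begin{lemma}[Solutions of the loop equations are stationary]\label{L:frozen}
Fix $\Lambda$, $G$ and $\beta$. Let $U^k$ solve \eqref{eq:SDE} with matrix size $N_k\to\infty$. Suppose that $\mathcal S_x(w)(U^k(0))\to0$ in $L^1$ for all $x$ and all words $w$. Then for all $t$ and all words $w$,
\[
\lim_{k\to\infty}\E|\tr w(U^k(t))-\tr w(U^k(0))|=0.
\]
\end{lemma}

\subsection{Expansion in the noise strength}

Fix $L$ and a time horizon $T$. Let $W_e=\sum_\nu T_\nu W_{(e,\nu)}$, where the $W_\alpha$ are independent real Brownian motions with filtration $(\mathcal F_t)$. For real $\eps$, let $U^\eps$ solve
\begin{equation}\label{eq:SDEpin}
dU_x=U_x\Big(\eps(K^\circ dW)_x-\varphi^\circ_x(U)\,dt-\tfrac{\eps^2}2\Gamma^\circ(x,x)\,dt\Big),\qquad U(0)\equiv1.
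\end{equation}
Its generator is $\cL^\circ$. For fixed $N$, the solution is smooth in $\eps$, and its derivatives have all moments, locally uniformly in $(\eps,t)$; see \cite{Kun90}. The same holds for the linear equation \eqref{eq:zeta} below. We denote the $n$-th Taylor coefficient at $\eps=0$ by a superscript $(n)$. Thus $F^{(n)}(t)$ is the $n$-th coefficient of $F(U^\eps(t))$, and we set $F^{[m]}=\sum_{n\leq m}\eps^nF^{(n)}$. Note that $\bF^{(0)}=0$.

For nonnegative random variables $Y$ that depend on $N$ and on time parameters in $[0,T]$, let
\[
\nn Y=\sup_{p<\infty}\ \limsup_{N\to\infty}\ \sup_{\text{times}}\ \E[Y^p]^{1/p}.
\]
This quantity is subadditive, and it is submultiplicative by H\"older's inequality. Letting $p\to\infty$ shows two more properties:
\begin{equation}\label{eq:nn}
\nn{\max_{j\leq m}Y_j}=\max_{j\leq m}\nn{Y_j},\qquad\qquad
\nn Y<\lambda\ \Longrightarrow\ \lim_{N\to\infty}\sup_{\text{times}}\E[Y^q1_{Y>\lambda}]=0\ \text{ for all }q.
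\end{equation}
In the first one, $m$ is any number independent of $N$.

\begin{proposition}[Bounds on the Taylor coefficients]\label{P:taylor}
There is $\rho=\rho(d)>0$ such that for all $L$ and $T$,
\[
\sum_{n\geq1}\rho^n\nn{\|\bF^{(n)}\|}\leq\theta.
\]
\end{proposition}

\begin{lemma}[Summation]\label{L:sum}
Let $0<\eps\leq\rho/2$, and let $F$ be a fixed linear combination of words. Then
\[
\lim_{m\to\infty}\limsup_{N\to\infty}\ \sup_{t\leq T}\E|F(U^\eps(t))-F^{[m]}(t)|=0.
\]
\end{lemma}

\subsection{Proofs of stochastic intermediate results}

We fix a $\frac18$-net $\mathcal N$ of the unit sphere of $\C^N$ with at most $17^{2N}\leq e^{6N}$ points. Replacing unit vectors $u,v$ by nearest points of $\mathcal N$ changes $u^*Av$ by at most $\frac14\|A\|$.

\begin{proof}[Proof of Lemma~\ref{L:apriori}]
\step1 Diamagnetic inequality.

We recall the reflection positivity argument of \cite{FSS76,BFS79}. On the torus, for matrices with $\|A_e\|\leq1$, set
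\[
\mathcal Z(A)=\int\exp\Big(\beta N\sum_e\re\Tr(a_eA_e)\Big)\prod_xdU_x.
\]
We claim that $\mathcal Z(A)\leq\mathcal Z(1)$. Cut the torus into two halves by a pair of opposite hyperplanes through midpoints of edges. The crossing edges contribute a factor $\exp(\xi\cdot O\xi')$. Here the real vectors $\xi,\xi'$ list the suitably scaled boundary matrices of the two halves, and $O$ is a contraction. Expand this factor as $\sum_m\frac1{m!}\xi^{\otimes m}\cdot O^{\otimes m}\xi'^{\otimes m}$, integrate over each half, and apply Cauchy--Schwarz. This gives $\mathcal Z(A)^2\leq\mathcal Z(A')\mathcal Z(A'')$. The fields $A',A''$ equal $1$ on the crossing edges and are otherwise obtained by reflecting one of the halves, taking adjoints on edges whose orientation is reversed.

Among the maximizers of $\mathcal Z$, choose $A$ with the fewest edges where $A_e\neq1$. If there is such an edge, cut through it. Then $A'$ and $A''$ are maximizers, and one of them has fewer such edges. This contradiction proves the claim.

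\step2 Tail bounds in one direction.

Fix a unit vector $v$ and $c\neq0$. Take $A_e=\exp(\mp isc_evv^*)$ and use $|e^{iy}-1-iy|\leq y^2/2$. Alternatively, take $A_e=1-2vv^*$ on a single edge. Step 1 gives
\[
\mu_{N,L}\big[e^{\pm\beta Ns\,v^*(-iJ(c))v}\big]\leq e^{\beta Ns^2\|c\|_2^2/2},\qquad
\mu_{N,L}\big[e^{-2\beta N\re v^*a_ev}\big]\leq1.
\]
Let $E$ be one of the events
\[
\{\pm v^*(-iJ(c))v>4t\beta^{-1/2}\|c\|_2\},\qquad\{\re v^*a_ev<-\tfrac14\}.
\]
By Markov's inequality, $\mu_{N,L}(E)\leq q$, with $q=e^{-8Nt^2}$ and $q=e^{-\beta N/2}$, respectively. Choosing $A$ in this way on several disjoint supports at once shows more: any $m$ translates of $E$ with disjoint supports occur simultaneously with probability at most $q^m$.

Now let $\mu\in\mathcal G_N(\beta)$. By the DLR equations, its marginal on $\{1,\dots,L\}^d$ has density at most $\exp(C\beta N^2L^{d-1})$ with respect to $\mu_{N,L}$. For large $L$, choose $m\geq L^d/C_E$ translates of $E$ with disjoint supports in this box, and let $Y$ count those that occur. By Jensen's inequality,
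\[
m\mu(E)\leq\log\mu[e^Y]\leq C\beta N^2L^{d-1}+m\log(1+2q).
\]
Letting $L\to\infty$ gives $\mu(E)\leq2q$.

\step3 Conclusion.

Since $\|J(c)\|\leq\frac43\max_{v\in\mathcal N}|v^*J(c)v|$, a union bound gives the first estimate. In the same way, $\frac12(a_e+a_e^*)\geq-\frac12$ outside an event of probability $2e^{6N-\beta N/2}\leq2e^{-\beta N/4}$. In that case every eigenvalue $e^{iy}$ of $a_e$ has $|y|\leq\frac{2\pi}3$, and hence $|e^{iy}-1|\leq2|\sin y|$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:SD}]
Integration by parts in $U_x$ gives, for smooth local $\Phi$,
\begin{equation}\label{eq:IBP}
\beta\,\mu\big[\tr\big((\nabla^*J)_xw\big)\Phi\big]=\sum_\nu\mu\big[X_x^\nu\big(\tr(T_\nu w)\Phi\big)\big].
\end{equation}
By the first formula in \eqref{eq:magic}, this says $\mu[\mathcal S_x(w)\Phi]=\sum_\nu\mu[\tr(T_\nu w)X_x^\nu\Phi]$. Take $\Phi=\overline{\mathcal S_x(w)}$, which is again a polynomial in traces of words, and use the second formula in \eqref{eq:magic}.
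\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:contract}]
Quantities with a prime belong to $V$. Let $Z=U^*V$, $\eta=Z_+Z_-^*-1$, and $\delta=g-g'=-U_+\eta U_-^*$. Set $D(t)=\sum_i\E|\delta_{(0,i)}|^2$. The law of $(U(t),V(t))$ is translation invariant, and $|\nabla Z|=|\eta|=|\delta|$. Summing along a shortest path gives
\begin{equation}\label{eq:path}
\E|U_xU_y^*-V_xV_y^*|^2=\E|Z_x-Z_y|^2\leq C|x-y|^2D.
\end{equation}
It therefore suffices to prove that $\frac d{dt}D\leq-D+C(\mathcal E(U)+\mathcal E(V))$.

We have $U_+JU_-^*=\frac12(g^2-1)$. It\^o's formula and \eqref{eq:magic} thus yield
\[
dg=\eps U_+(P\,dW)U_-^*-\tfrac12(g^2-1)\,dt+U_+(J-\nabla\varphi)U_-^*\,dt-\kappa g\,dt,
\]
where $\kappa_{(x,i)}=\eps^2(\Gamma(0)-\Gamma(\mathbf e_i))\geq0$. The last term contributes a nonpositive amount to $\frac d{dt}D$. We estimate the other three contributions.

\step1 The quadratic term. It contributes the expectation of
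\[
-\langle\delta,g\delta+\delta g'\rangle\leq-(2-2\theta)|\delta|^2+4\exc(a-1)+4\exc(a'-1),
\]
summed over the edges $(0,i)$.

\step2 The transverse current. The term coming from $U$ contributes
\[
-2\sum_i\E\langle\eta,\curl^*b+L^{-1}h+r\rangle_{(0,i)}.
\]
By translation invariance we may sum by parts, and we may average $\eta_{(0,i)}$ along the line $\ell_i$ through this edge when it is paired with $h_i$. The contribution then equals
\[
-2\sum_{i<j}\E\langle\curl\eta,b\rangle_{(0,i,j)}-2L^{-2}\sum_i\E\Big\langle\sum_{e\in\ell_i}\eta_e,h_i\Big\rangle-2\sum_i\E\langle\eta,r\rangle_{(0,i)}.
\]
By Lemma~\ref{L:null} this is at most $2(d-1)\theta D+2\theta D+C\mathcal E(U)$. The term coming from $V$ is estimated in the same way, with the roles of $U$ and $V$ exchanged.

\step3 The noise. The martingale part of $dg_e$ is
\[
\frac\eps2\sum_fP(e,f)\Big(U_{e^+}U_{f^+}^*\,dB_f\,U_{f^-}U_{e^-}^*-U_{e^+}U_{f^-}^*\,dB_f^*\,U_{f^+}U_{e^-}^*\Big).
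\]
For fixed matrices, $\E|AB_f(1)A'|^2=2|A|^2|A'|^2$. We subtract the corresponding expression for $V$ and replace the left and right factors one at a time. By \eqref{eq:path} and \eqref{eq:kernels}, the quadratic variation contributes at most
\[
C\eps^2D\max_e\sum_fP(e,f)^2(1+|e^--f^-|)^2\leq C\eps^2D.
\]

Altogether,
\[
\tfrac d{dt}D\leq\big(-2+(4d+2)\theta+C\eps^2\big)D+C\big(\mathcal E(U)+\mathcal E(V)\big).
\]
We have $(4d+2)\theta\leq\frac12$, and $C\eps^2\leq\frac12$ for $\beta\geq\beta_1(d)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:frozen}]
In this proof, constants may depend on $\Gamma$ and $\beta$. Each occurrence of $u_y^{\pm1}$ in $w$ contributes a term $\pm\tr(T_\nu\tilde w)$ to $X_y^\nu\tr w$, where $\tilde w$ is a cyclic rotation of $w$. By \eqref{eq:gen}, it contributes $\mp\beta^{-1}\sum_x\Gamma(x-y)\mathcal S_x(\tilde w)$ to $\cL\tr w$. In particular $(\cL\tr w)(U^k(0))\to0$ in $L^1$. By \eqref{eq:magic}, the martingale part of $\tr w(U^k(t))$ has variance $O(N_k^{-2})$. Set
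\[
\delta_\ell(t)=\sup_{|w|\leq\ell}\ \limsup_{k\to\infty}\E|\tr w(U^k(t))-\tr w(U^k(0))|\leq2.
\]
In \eqref{eq:SD}, each position in the word gives at most one splitting, and all traces are bounded by one. Hence It\^o's formula and Fatou's lemma give
\[
\delta_\ell(t)\leq C\ell\int_0^t\Big(\delta_{\ell+2}+\sum_{j\leq\ell}\delta_j\Big)ds.
\]
Let $m_y(t)=\sup_\ell y^\ell\delta_\ell(t)$. For $\frac14\leq y<y'\leq\frac12$, the integrand is at most $C(y')^{-\ell}m_{y'}$, and $\ell(y/y')^\ell\leq C/(y'-y)$. Thus
\[
m_y(t)\leq\frac C{y'-y}\int_0^tm_{y'}\,ds.
\]
Iterating $j$ times with increments $\frac1{4j}$ gives $m_{1/4}(t)\leq2(4Cjt)^j/j!$. This tends to zero as $j\to\infty$ if $t\leq\frac1{12C}$. We repeat the argument on successive intervals of this length.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:taylor}]
Write $\omega_n(t)=\|\bF^{(n)}(t)\|$ and $m_n=\nn{\omega_n}$.

\step1 Martingale representation.

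Let $v$ be a $\uN$-valued edge field. For $t\geq s$, let $\zeta$ solve
\begin{equation}\label{eq:zeta}
d\zeta=\big(-\zeta+\eps^2R\zeta-\mathcal M(\bF(U^\eps),\zeta)\big)dt+\eps\sum_\alpha S_\alpha\zeta\,dW_\alpha,\qquad\zeta(s)=Pv.
\end{equation}
Fix $F\in\mathcal O$ and put $F_t=e^{t\cL^\circ}F$. By It\^o's formula,
\begin{equation}\label{eq:clark}
F(U^\eps(t))-\E F(U^\eps(t))=\eps\int_0^tA(s,t)\,dW(s),\qquad A(s,t)v:=(X_{K^\circ v}F_{t-s})(U^\eps(s)).
\end{equation}
The right-hand side in Lemma~\ref{L:lin}~(i) is the generator of $(U^\eps,\zeta)$, applied to the function $(U,\zeta)\mapsto X_{K^\circ\zeta}f(U)$. Therefore $u\mapsto(X_{K^\circ\zeta(u)}F_{t-u})(U^\eps(u))$ is a martingale on $[s,t]$. With Lemma~\ref{L:lin}~(ii) we obtain
\begin{equation}\label{eq:grad}
A(s,t)v=\E\big[\mathcal D_F\zeta(t)+\mathcal D_F'\big(\bF(U^\eps(t)),\zeta(t)\big)\,\big|\,\mathcal F_s\big].
\end{equation}

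\step2 The linearized dynamics.

For $2\leq q<4$ define
\[
y_{n,q}(s,t)=e^{(t-s)/2}\sup_{\|v\|_2\leq1}\E\big[\|\zeta^{(n)}(t)\|_2^q\,\big|\,\mathcal F_s\big]^{1/q},\qquad y_n=\sup_{2\leq q<4}\nn{y_{n,q}},
\]
where $v$ ranges over a countable dense set. Since $\zeta^{(0)}(t)=e^{-(t-s)}Pv$, we have $y_0\leq1$. For $n\geq1$ we have $\zeta^{(n)}(s)=0$ and
\[
d\zeta^{(n)}=\Big(-\zeta^{(n)}+R\zeta^{(n-2)}-\sum_{j=1}^n\mathcal M(\bF^{(j)},\zeta^{(n-j)})\Big)dt+\sum_\alpha S_\alpha\zeta^{(n-1)}dW_\alpha,
\]
where terms with negative index vanish. Choose $q'\in(q,4)$ and $q''<\infty$ with $\frac1q=\frac1{q'}+\frac1{q''}$. We apply Duhamel's formula and Lemma~\ref{L:lin}~(iii). Conditionally on $\mathcal F_s$, we then use the inequalities of Minkowski, H\"older and Burkholder--Davis--Gundy. For Hilbert space valued martingales and $2\leq q\leq4$, the constant in the last one is universal. This gives
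\begin{align*}
y_{n,q}(s,t)\leq{}&C\int_s^te^{-\frac{t-u}2}\Big(y_{n-2,q}(s,u)+\sum_{j=1}^n\E[\omega_j(u)^{q''}|\mathcal F_s]^{1/q''}y_{n-j,q'}(s,u)\Big)du\\
&+C\Big(\int_s^te^{-(t-u)}y_{n-1,q}(s,u)^2\,du\Big)^{1/2}.
\end{align*}
By Jensen's inequality, $\nn{\E[\omega_j(u)^{q''}|\mathcal F_s]^{1/q''}}\leq m_j$. Hence
\begin{equation}\label{eq:recy}
y_n\leq C\Big(y_{n-1}+y_{n-2}+\sum_{j=1}^nm_jy_{n-j}\Big).
\end{equation}

\step3 Fluctuations at the next order.

By \eqref{eq:grad}, the norm of $A^{(n)}(s,t)$ as a map from $\|\cdot\|_2$ to $|\cdot|$ satisfies
\[
\nn{e^{(t-s)/2}\|A^{(n)}(s,t)\|}\leq C\Big(y_n+\sum_{j=1}^nm_jy_{n-j}\Big).
\]
By \eqref{eq:clark}, $F^{(n+1)}(t)-\E F^{(n+1)}(t)=\int_0^tA^{(n)}(s,t)\,dW(s)$. The martingale inequality of Lemma~\ref{L:BDG} now gives
\[
\nn{\|F^{(n+1)}-\E F^{(n+1)}\|}\leq C\Big(y_n+\sum_{j=1}^nm_jy_{n-j}\Big).
\]

\step4 Expectations.

The law of $U^\eps(t)$ is invariant under conjugation by a constant unitary matrix and under entrywise complex conjugation. So the expectation of every word is a real multiple of the identity. Since $J$ is skew-Hermitian, $\E J=0$. Thus $\varphi^\circ$, $b$ and $h$ are centered. If $F$ is $U_x-1$ or $a_e-1$, then $1+F$ is unitary, and so $\E F=-\frac12\E\tr F^*F$. Since $F^{(0)}=0$, this gives $\|\E F^{(n+1)}\|\leq\sum_{j=1}^n\E[\omega_j\omega_{n+1-j}]$. The set $\mathcal O$ is finite and does not depend on $N$. By \eqref{eq:nn} and Step 3,
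\begin{equation}\label{eq:recm}
m_{n+1}\leq C\Big(y_n+\sum_{j=1}^nm_jy_{n-j}\Big)+\sum_{j=1}^nm_jm_{n+1-j}.
\end{equation}

\step5 Induction.

Let $C_*\geq1$ bound the constants in \eqref{eq:recy} and \eqref{eq:recm}. It depends only on $d$. Set $\theta_*=\min\{\theta,\frac1{4C_*}\}$ and $\rho=\frac{\theta_*}{8C_*}$. The sums $M_n=\sum_{j\leq n}\rho^jm_j$ and $Y_n=\sum_{j\leq n}\rho^jy_j$ satisfy $M_0=0$, $Y_0\leq1$, and
\[
M_{n+1}\leq C_*\rho(1+M_n)Y_n+M_n^2,\qquad Y_{n+1}\leq1+C_*(2\rho+M_{n+1})Y_n.
\]
Suppose $M_n\leq\theta_*$ and $Y_n\leq2$. Then $M_{n+1}\leq\frac12\theta_*+\theta_*^2\leq\theta_*$, and in turn $Y_{n+1}\leq2$. Thus $M_n\leq\theta$ for all $n$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:sum}]
By Proposition~\ref{P:taylor}, $Y:=\max_x\|U_x^{[m]}\|$ satisfies $\nn Y\leq2$. The difference $F(U^{[m]})-F^{[m]}$ contains only powers $\eps^n$ with $n>m$; here $u_x^{-1}$ is evaluated as $(U_x^{[m]})^*$. By submultiplicativity and $\eps\leq\rho/2$,
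\begin{equation}\label{eq:tail}
\nn{\|F(U^{[m]})-F^{[m]}\|}\leq C_F2^{-m}.
\end{equation}
The drift $\Psi_x(U)$ in \eqref{eq:SDEpin} is a cubic polynomial in $U$ and $U^*$. Its coefficients are polynomials in $\eps$ that do not depend on $N$. Summing the equations for the Taylor coefficients gives
\[
dU_x^{[m]}=\eps\big(U_x^{[m]}-\eps^mU_x^{(m)}\big)(K^\circ dW)_x+\big(\Psi_x(U^{[m]})+E_x\big)dt,
\]
and as in \eqref{eq:tail}, $\nn{\|E_x\|+\eps^m\|U_x^{(m)}\|}\leq C_L2^{-m}$.

Let $\Xi=U^\eps-U^{[m]}$. We have $|\Psi_x(U^\eps)-\Psi_x(U^{[m]})|\leq C_L(1+Y)^2\|\Xi\|_2$ and $\|\Xi\|_2\leq C_L(1+Y)$. We apply It\^o's formula and use \eqref{eq:nn} to discard the event $\{Y>3\}$. This gives
\[
\tfrac d{dt}\E\|\Xi\|_2^2\leq C_L\E\|\Xi\|_2^2+C_L4^{-m}+o(1)\qquad\text{as }N\to\infty,
\]
uniformly in $t\leq T$. By Gronwall's lemma, $\limsup_N\sup_{t\leq T}\E\|\Xi\|_2^2\leq C_{L,T}4^{-m}$. The claim follows from \eqref{eq:tail} and $|F(U^\eps)-F(U^{[m]})|\leq C_F(1+Y)^{\deg F}\|\Xi\|_2$.
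\end{proof}

\section{Proof of the qualitative result: Theorem~\ref{T:1}}\label{S:qual}

We choose $\beta_0\geq\max\{24,\beta_1,8\rho^{-2}\}$ so large that $12\beta_0^{-1/2}\leq\theta$ and $6C\beta_0^{-1/2}\leq\theta$, with $C$ from \eqref{eq:l2}. Let $\beta\geq\beta_0$.

\begin{proof}[Proof of Theorem~\ref{T:1}]
\step1 Admissible sequences.

Fix $\Lambda$. We call a sequence of random configurations $U^k\in\mathrm U(N_k)^\Lambda$ with $N_k\to\infty$ \emph{admissible} if it has the following three properties.
\begin{enumerate}[label=(A\arabic*)]
\item The law of $U^k$ is translation invariant.
\item $\mathcal S_x(w)(U^k)\to0$ in $L^1$ for all $x$ and all words $w$.
\item For each finitely supported real $c$ and each edge $e$, the inequalities $\|J(c)\|\leq6\beta^{-1/2}\|c\|_2$ and $\|a_e-1\|\leq2\|J_e\|$ hold with probability tending to one.
\end{enumerate}
By Lemmas~\ref{L:apriori} and \ref{L:SD}, samples of $\mu_{N_k,L}$ are admissible on $\Lambda_L$. On $\Z^d$, samples of any $\mu_k\in\mathcal G_{N_k}(\beta)$ are admissible. So are the periodic extensions of samples of $\mu_{N_k,L_k}$ whenever $L_k\to\infty$, because each condition in (A2) and (A3) involves only finitely many sites.

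For fixed $G$, the matrices that enter $\mathcal E$ have deterministically bounded norms. By (A3), \eqref{eq:l2} and the choice of $\beta_0$, every admissible sequence therefore satisfies
\begin{equation}\label{eq:Esmall}
\limsup_{k\to\infty}\mathcal E(U^k)\leq\sigma,\qquad\sigma:=\begin{cases}0&\text{on }\Lambda_L,\\C\|\Pi^n\delta_0\|_2&\text{on }\Z^d.\end{cases}
\end{equation}
On $\Z^d$ we have $\sigma\to0$ as $n\to\infty$, by Plancherel's theorem.

\step2 Comparison of two sequences.

Let $U^k$ and $V^k$ be independent admissible sequences, with matrix sizes $N_k$ and $N_k'$. We claim that for every loop $w$,
\begin{equation}\label{eq:compare}
\lim_{k\to\infty}\E|\tr w(U^k)-\tr w(V^k)|^2=0.
\end{equation}
Replace $U^k_x$ by $U^k_x\otimes1_{N_k'}$ and $V^k_x$ by $V^k_x\otimes1_{N_k}$. This preserves normalized traces of words and operator norms, and hence admissibility. The two sequences now have the same size. We use them as initial data in \eqref{eq:SDE}, with a common noise.

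By Lemma~\ref{L:frozen}, the traces of all words at times $s$ and $0$ agree asymptotically, for each of the two solutions. By \eqref{eq:exc} and the Weierstrass theorem, the random variable inside $\mathcal E$ is a limit of polynomials in such traces, uniformly in the configuration and in $N$. So \eqref{eq:Esmall} also holds for $U^k(s)$ and $V^k(s)$, for each $s$. Lemma~\ref{L:contract} and Fatou's lemma now give
\[
\limsup_{k\to\infty}\E|\tr w(U^k)-\tr w(V^k)|^2=\limsup_{k\to\infty}\E|\tr w(U^k(t))-\tr w(V^k(t))|^2\leq C_w(e^{-t}+2\sigma).
\]
The left-hand side depends neither on $t$ nor on $n$. Letting both tend to infinity proves \eqref{eq:compare}.

\step3 Conclusion.

By independence, the expectation in \eqref{eq:compare} is the sum of the two variances and the squared distance of the two means. Hence the variances tend to zero. Subsequences of admissible sequences are admissible, so the means converge, to a limit that depends only on $\Lambda$, $\beta$ and $w$. The examples in Step 1 now give (i) and (ii).
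\end{proof}

\section{Proofs of the quantitative results: Theorem~\ref{T:2} and Corollary~\ref{C:free}}\label{S:quant}

\subsection{Spin-wave coefficients: proof of Theorem~\ref{T:2}, part (i)}

\begin{proof}
We combine moment bounds with repeated integration by parts, in the spirit of \cite{GO23}. Replacing $U_x$ by $U_xU_0^*$ does not change loops. We may thus work with the Gibbs measure $\mu$ pinned by $U_0=1$, for which \eqref{eq:IBP} holds at all $x\neq0$.

Consider products of traces, where each trace is taken of a product of letters $u_x^{\pm1}$ and \emph{marked} factors $(u_x-1)$. Let $\mathcal W_n$ be the span over $\C[N^{-2}]$ of such expressions with at least $n$ marked factors in total. Since $u^{-1}-1=-u^{-1}(u-1)$, we have $\mathcal W_0=\C[N^{-2}]+\mathcal W_1$. The norm $\|U_x-1\|$ is bounded by the sum of $\|a_e-1\|$ along a path from $0$ to $x$. Lemma~\ref{L:apriori} therefore gives
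\begin{equation}\label{eq:Wn}
|\mu[\Phi]|\leq C_{\Phi,L}\,\beta^{-n/2}\qquad\text{for }\Phi\in\mathcal W_n,\text{ uniformly in }N.
\end{equation}

We claim that for $\Phi\in\mathcal W_n$ with $n\geq1$, there are $\Phi'\in\mathcal W_{n+1}$ and $\Phi''\in\mathcal W_0$, independent of $\beta$, such that
\begin{equation}\label{eq:reduce}
\mu[\Phi]=\mu[\Phi']+\beta^{-1}\mu[\Phi''].
\end{equation}
By linearity and cyclicity we may assume $\Phi=\tr((u_x-1)v)\Phi_1$. Up to terms with two or more marked factors, $J$ equals $\nabla u$. In the same sense, $u_x-1$ equals
\[
\varphi_x^\circ=\sum_{y\neq0}\Gamma^\circ(x,y)(\nabla^*J)_y.
\]
So replacing $u_x-1$ by this sum changes $\Phi$ by an element of $\mathcal W_{n+1}$. Now \eqref{eq:IBP} and \eqref{eq:magic} give \eqref{eq:reduce}.

Apply \eqref{eq:reduce} repeatedly until the first term lies in $\mathcal W_{2m}$, and then use \eqref{eq:Wn}. For every $\Phi\in\mathcal W_0$ we obtain
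\[
\mu[\Phi]=Q(N^{-2})+\beta^{-1}\mu[\tilde\Phi]+O(\beta^{-m}),
\]
uniformly in $N$, with a polynomial $Q$ and some $\tilde\Phi\in\mathcal W_0$. Induction on $m$ gives the expansion. Its coefficients do not depend on $m$, because asymptotic expansions at fixed $N$ are unique.
\end{proof}

\subsection{The planar series: proof of Theorem~\ref{T:2}, parts (ii) and (iii)}

\begin{proof}
Fix $L$ and $w$. For $\beta\geq\beta_0$ we have $\eps=(2/\beta)^{1/2}\leq\rho/2$.

\step1 Relaxation to equilibrium. We claim that for every $T$,
\begin{equation}\label{eq:relax}
\limsup_{N\to\infty}\big|\E\tr w(U^\eps(T))-\tau_{\beta,L}(w)\big|\leq C_we^{-T/2}.
\end{equation}
Let $U$ and $V$ solve \eqref{eq:SDE} with a common noise, where $U(0)\equiv1$ and $V(0)$ has law $\mu_{N,L}$. The process $V$ is stationary, and $\mathcal E(V(s))\to0$ by \eqref{eq:Esmall}.

Call a function invariant if it is unchanged when all $U_x$ are multiplied on the right by the same unitary matrix. Such functions are annihilated by $\sum_xX_x^\nu$, and this operator commutes with each $X_y^\nu$. Moreover, $\Gamma^\circ(x,y)-\Gamma(x-y)$ is a function of $x$ plus a function of $y$, and $\varphi^\circ-\varphi$ does not depend on the site. Hence $\cL$ and $\cL^\circ$ agree on invariant functions, and they preserve this class. Consequently $\E f(U(t))=\E f(U^\eps(t))$ for continuous invariant $f$. This applies to $\tr w$ and to the excesses in $\mathcal E$.

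For $F\in\mathcal O$ we have
\[
\exc(F(U^\eps))\leq|F(U^\eps)-F^{[m]}|+(\|F^{[m]}\|-\theta)_+.
\]
Proposition~\ref{P:taylor} gives $\nn{\|F^{[m]}\|}\leq\theta/2$. By \eqref{eq:nn} and Lemma~\ref{L:sum}, we conclude that $\sup_{s\leq T}\mathcal E(U(s))\to0$ as $N\to\infty$. Now \eqref{eq:relax} follows from Lemma~\ref{L:contract} and Theorem~\ref{T:1}~(i).

\step2 Proof of (ii).

Let $c_n(N,T)$ be the $n$-th Taylor coefficient of $\E\tr w(U^\eps(T))$. It vanishes for odd $n$, by the symmetry $W\mapsto-W$. Proposition~\ref{P:taylor} gives
\[
\limsup_{N\to\infty}|c_n(N,T)|\leq(1+\theta)^{|w|}\rho^{-n}\leq2^{|w|}\rho^{-n}.
\]
For each $T$, choose a subsequence of $N$ along which all $c_n(N,T)$ converge, and call the limits $c_n(T)$. By Lemma~\ref{L:sum} and \eqref{eq:relax},
\[
\Big|\sum_nc_n(T)\eps^n-\tau_{\beta,L}(w)\Big|\leq C_we^{-T/2}\qquad\text{for all }\beta\geq\beta_0.
\]
Next choose a sequence $T\to\infty$ along which all $c_n(T)$ converge, with limits $c_n$. Neither choice depends on $\beta$. By dominated convergence,
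\[
\tau_{\beta,L}(w)=\sum_k2^kc_{2k}\beta^{-k},\qquad|2^kc_{2k}|\leq2^{|w|}(2\rho^{-2})^k\leq2^{|w|}(\beta_0/4)^k.
\]
On the other hand, letting $N\to\infty$ in part (i) shows that $\sum_k\pi_{k,L}(w)\beta^{-k}$ is the asymptotic expansion of $\tau_{\beta,L}(w)$ as $\beta\to\infty$. Thus $\pi_{k,L}(w)=2^kc_{2k}$, which proves \eqref{eq:planar}.

\step3 Proof of (iii).

By \eqref{eq:planar}, every sequence $L\to\infty$ has a subsequence along which all $\pi_{k,L}(w)$ converge. By Theorem~\ref{T:1}~(ii) and dominated convergence, the limiting series equals $\tau_\beta(w)$ for all $\beta\geq\beta_0$. This determines its coefficients. Hence the limits do not depend on the subsequence.
\end{proof}

\subsection{The free energy: proof of Corollary~\ref{C:free}}

\begin{proof}
Let $f_{N,L}=-(N^2L^d)^{-1}\log Z_{N,L}$. By symmetry, $f_{N,L}'(\beta)=d(1-\mu_{N,L}[\tr w_0])$. Let $\Delta^\circ$ be the Laplacian with the row and column of the origin removed. The volume of $\UN$ in the metric $N^2\langle\cdot,\cdot\rangle$ is
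\[
v_N=\frac{N^{N^2/2}(2\pi)^{N(N+1)/2}}{\prod_{k=1}^{N-1}k!}.
\]
By Stirling's formula, $\gamma_N:=N^{-2}\log v_N-\frac12\log(2\pi)\to\frac34$. Laplace's method for the pinned integral gives $f_{N,L}(s)$ up to $o(1)$ as $s\to\infty$. Integrating back to $\beta$, we find
\[
f_{N,L}(\beta)=(1-L^{-d})\big(\tfrac12\log\beta+\gamma_N\big)+\frac{\log\det\Delta^\circ}{2L^d}-\int_\beta^\infty\Big(f_{N,L}'(s)-\frac{1-L^{-d}}{2s}\Big)ds.
\]
Since the integral converges, the terms of order $s^0$ and $s^{-1}$ in the expansion of the integrand vanish. By Theorem~\ref{T:2}~(i), the integrand is therefore bounded by $C_Ls^{-2}$, uniformly in $N$. As $N\to\infty$, it converges to $-d\sum_{k\geq2}\pi_{k,L}(w_0)s^{-k}$.

We then let $L\to\infty$, using \eqref{eq:planar}, Theorem~\ref{T:2}~(iii), and the identity $\det\Delta^\circ=L^{-d}\prod_{\xi\neq0}\lambda(\xi)$, where $\xi$ ranges over the dual torus. This gives the stated formula for the iterated limit.

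Finally, each edge term of $H$ lies in $[0,2]$. Cutting $\Lambda_{LL'}$ into cubes of side $L$ therefore shows that $|f_{N,L}-f_{N,LL'}|\leq C\beta/L$, uniformly in $N$. So $|f_{N,L}-f_{N,L'}|\leq C\beta(1/L+1/L')$, and the joint limit equals the iterated one.
\end{proof}

\appendix

\section{Green function estimates}\label{A:green}

\begin{proof}[Proof of Lemma~\ref{L:green}]
On $[-\pi,\pi]^d$, the symbol of $\Pi$ satisfies $0\leq1-\frac1{4d}\lambda(\xi)\leq e^{-|\xi|^2/C}$, and its gradient is $O(|\xi|)$. Hence the derivatives of order $m\leq d+3$ of the symbol of $\nabla^j\Pi^k$ are bounded by $C(k+1)^{(m-j)/2}e^{-k|\xi|^2/C}$. Integration by parts in the Fourier integral gives, on $\Z^d$,
\[
|\nabla^j\Pi^k\delta_0(x)|\leq C(k+1)^{-\frac{d+j}2}\Big(1+\frac{|x|}{\sqrt{k+1}}\Big)^{-d-3}.
\]
Summing over $k$ proves the claim on $\Z^d$.

On the torus, $\nabla^jG=\frac1{4d}\sum_{k\geq0}\nabla^j\Pi^k\delta_0$. For $k\leq L^2$, periodization gives the same bound, with $|x|$ the distance on the torus. For $k>L^2$, the Fourier series gives the bound $CL^{-d-j}e^{-k/(CL^2)}$, since the zero mode does not contribute. These terms sum to at most $CL^{2-d-j}$.
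\end{proof}

\section{A martingale inequality in operator norm}

The following is a matrix version of the free Burkholder--Gundy inequality of Biane and Speicher \cite{BS98}. We prove it by the good-$\lambda$ method \cite{Bur73}.

\begin{lemma}\label{L:BDG}
Let $W$ be as in \eqref{eq:SDEpin}. Let $A(s)$ be adapted real linear maps from $\uN$-valued edge fields, normed by $\|\cdot\|_2$, to matrices, normed by $|\cdot|$. Set
\[
M(u)=\int_0^uA\,dW,\qquad\hat M=\sup_{u\leq t}\|M(u)\|,\qquad\sigma^2=\int_0^t\|A(s)\|^2ds.
\]
Then $\E[\hat M^p]^{1/p}\leq32\,\E[\sigma^p]^{1/p}$ for $2\leq p\leq N-1$.
\end{lemma}

\begin{proof}
We may assume $\E\sigma^p<\infty$. Then $\E\hat M^p<\infty$ by the ordinary Burkholder--Davis--Gundy inequality. For unit vectors $v,v'$ we have $|v^*Yv'|\leq\sqrt N|Y|$. The fields $N\delta_eT_\nu$ are orthonormal for $\|\cdot\|_2$. Hence the quadratic variation of $\re v^*Mv'$ is at most $\sigma^2/N$. Moreover $\|M\|\leq\frac43\max_{v,v'\in\mathcal N}\re v^*Mv'$. The exponential martingale inequality and a union bound give
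\[
\Prob(\hat M>\lambda,\ \sigma\leq\lambda/8)\leq e^{12N}e^{-18N}\leq e^{-N}.
\]
Apply this conditionally to the increments of $M$ after the first time at which $\|M\|$ reaches $\lambda$. We obtain
\[
\Prob(\hat M>2\lambda)\leq e^{-N}\Prob(\hat M\geq\lambda)+\Prob(\sigma>\lambda/8).
\]
Integration against $p\lambda^{p-1}d\lambda$ yields $(1-2^pe^{-N})\E\hat M^p\leq16^p\E\sigma^p$. Since $2^pe^{-N}\leq\frac12$, the claim follows.
\end{proof}

\begin{thebibliography}{CDKM06}

\bibitem[BFS79]{BFS79}
D.~Brydges, J.~Fr\"ohlich, and E.~Seiler.
On the construction of quantized gauge fields. I. General results.
\emph{Ann. Physics}, 121:227--284, 1979.

\bibitem[BKK$^+$85]{BKK85}
G.~G. Batrouni, G.~R. Katz, A.~S. Kronfeld, G.~P. Lepage, B.~Svetitsky, and K.~G. Wilson.
Langevin simulations of lattice field theories.
\emph{Phys. Rev. D}, 32:2736--2747, 1985.

\bibitem[BS98]{BS98}
P.~Biane and R.~Speicher.
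Stochastic calculus with respect to free Brownian motion and analysis on Wigner space.
\emph{Probab. Theory Related Fields}, 112:373--409, 1998.

\bibitem[Bur73]{Bur73}
D.~L. Burkholder.
Distribution function inequalities for martingales.
\emph{Ann. Probab.}, 1:19--42, 1973.

\bibitem[CDKM06]{CDKM06}
S.~Conti, G.~Dolzmann, B.~Kirchheim, and S.~M\"uller.
Sufficient conditions for the validity of the Cauchy--Born rule close to $SO(n)$.
\emph{J. Eur. Math. Soc.}, 8(3), 2006.

\bibitem[CGM09]{CGM09}
B.~Collins, A.~Guionnet, and E.~Maurel-Segala.
Asymptotics of unitary and orthogonal matrix integrals.
\emph{Adv. Math.}, 222:172--215, 2009.

\bibitem[Cha19]{Cha19}
S.~Chatterjee.
Rigorous solution of strongly coupled $SO(N)$ lattice gauge theory in the large $N$ limit.
\emph{Comm. Math. Phys.}, 366:203--268, 2019.

\bibitem[DL96]{DL96}
B.~K. Driver and T.~Lohrenz.
Logarithmic Sobolev inequalities for pinned loop groups.
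\emph{J. Funct. Anal.}, 140:381--448, 1996.

\bibitem[Fre88]{Fre88}
D.~S. Freed.
The geometry of loop groups.
\emph{J. Differential Geom.}, 28:223--276, 1988.

\bibitem[FSS76]{FSS76}
J.~Fr\"ohlich, B.~Simon, and T.~Spencer.
Infrared bounds, phase transitions and continuous symmetry breaking.
\emph{Comm. Math. Phys.}, 50:79--95, 1976.

\bibitem[FT02]{FT02}
G.~Friesecke and F.~Theil.
Validity and failure of the Cauchy--Born hypothesis in a two-dimensional mass-spring lattice.
\emph{J. Nonlinear Sci.}, 12:445--478, 2002.

\bibitem[GM22]{GM22}
A.~Guionnet and E.~Maurel-Segala.
Matrix models at low temperature.
arXiv:2210.05239, 2022.

\bibitem[GN15]{GN15}
A.~Guionnet and J.~Novak.
Asymptotics of unitary multimatrix models: the Schwinger--Dyson lattice and topological recursion.
\emph{J. Funct. Anal.}, 268:2851--2905, 2015.

\bibitem[GO23]{GO23}
A.~Giuliani and S.~Ott.
Low temperature asymptotic expansion for classical $O(N)$ vector models.
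arXiv:2302.07299, 2023.

\bibitem[GS81]{GS81}
F.~Green and S.~Samuel.
Chiral models: their implication for gauge theories and large $N$.
\emph{Nuclear Phys. B}, 190:113--150, 1981.

\bibitem[GS09]{GS09}
A.~Guionnet and D.~Shlyakhtenko.
Free diffusions and matrix models with strictly convex interaction.
\emph{Geom. Funct. Anal.}, 18:1875--1916, 2009.

\bibitem[GW80]{GW80}
D.~J. Gross and E.~Witten.
Possible third-order phase transition in the large-$N$ lattice gauge theory.
\emph{Phys. Rev. D}, 21:446--453, 1980.

\bibitem[Kun90]{Kun90}
H.~Kunita.
\emph{Stochastic Flows and Stochastic Differential Equations}.
Cambridge University Press, 1990.

\bibitem[Lem26]{Lem26}
T.~Lemoine.
The heat-kernel master field on $\Z^d$ at strong coupling.
arXiv:2606.28945, 2026.

\bibitem[NS18]{NS18}
S.~Neukamm and M.~Sch\"affner.
Quantitative homogenization in nonlinear elasticity for small loads.
\emph{Arch. Ration. Mech. Anal.}, 230:343--396, 2018.

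\bibitem[NSV21]{NSV21}
S.~Neukamm, M.~Sch\"affner, and M.~Varga.
Quantitative stochastic homogenization of nonlinearly elastic, random laminates.
arXiv preprint, 2021.

\bibitem[PW81]{PW81}
G.~Parisi and Y.-S. Wu.
Perturbation theory without gauge fixing.
\emph{Sci. Sinica}, 24:483--496, 1981.

\bibitem[RCV98]{RCV98}
P.~Rossi, M.~Campostrini, and E.~Vicari.
The large-$N$ expansion of unitary-matrix models.
\emph{Phys. Rep.}, 302:143--209, 1998.

\bibitem[SZZ23]{SZZ23}
H.~Shen, R.~Zhu, and X.~Zhu.
A stochastic analysis approach to lattice Yang--Mills at strong coupling.
\emph{Comm. Math. Phys.}, 400:805--851, 2023.

\bibitem[tH74]{tH74}
G.~'t~Hooft.
A planar diagram theory for strong interactions.
\emph{Nuclear Phys. B}, 72:461--473, 1974.

\bibitem[tH82]{tH82}
G.~'t~Hooft.
On the convergence of planar diagram expansions.
\emph{Comm. Math. Phys.}, 86:449--464, 1982.

\bibitem[tH83]{tH83}
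G.~'t~Hooft.
Rigorous construction of planar diagram field theories in four dimensional Euclidean space.
\emph{Comm. Math. Phys.}, 88:1--25, 1983.

\end{thebibliography}
\end{document}
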